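\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\EE{\mathbb E}
\newcommand\PP{\mathbb P}
\newcommand\WW{\mathbb W}
\newcommand\X{\mathfrak X}
\newcommand\LL{\mathcal L}
\newcommand\VV{\mathbf V}
\newcommand\Av{\mathbf A}
\newcommand\one{\mathbf 1}
\newcommand\om{\omega}
\newcommand\epsi{\varepsilon}
\newcommand\tr{\operatorname{tr}}
\newcommand\Hel{\operatorname{Hel}}
\newcommand\HS{{\mathrm{HS}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The area law for monitored free fermions]{Determinantal measures and\\ the area law for monitored free fermions}
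\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A chain of free fermions whose occupation numbers are measured continuously follows a random trajectory in the set of pure quasifree states. It has been disputed whether weak measurement leaves room for a critical phase with logarithmic entanglement.

We prove that it does not. For the nearest-neighbour chain and every positive measurement rate, the correlation kernel in the steady state decays faster than any power of the distance. Consequently, all R\'enyi entropies of an interval are bounded uniformly in its length.

The proof uses the link between quasifree states and determinantal measures. An entry of the kernel is dominated by the Hellinger integral attached to a transposition. After time reversal, this turns the problem into a quantitative question of disjointness of two measures, which we answer.
\end{abstract}

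\maketitle

\tableofcontents

\section{Introduction}\label{s1}

An orthogonal projection $K$ on $\ell^2(\Z)$ describes a pure state of free fermions. The entanglement of an interval $\Lambda$ with its complement depends only on the compression of $K$ to $\ell^2(\Lambda)$. The standard example is the ground state of the hopping Hamiltonian, for which $K$ is the discrete sine kernel (see Jin--Korepin \cite{JK}).

\smallskip
\noindent\textbf{Theorem.} \emph{For the discrete sine kernel, the entanglement entropy of an interval $\Lambda$ is $(\frac13+o(1))\log|\Lambda|$ as $|\Lambda|\to\infty$.}
\smallskip

Logarithmic growth is the mark of a critical state, while bounded entropy is called the \emph{area law}. We study an open problem about which of the two occurs when the fermions are being observed.

\subsection{Quasifree states and determinantal measures}

Let $\X=\Z/L\Z$ with $L$ even, and let $|x-y|$ be the distance on this ring. The Fock space $\bigwedge\ell^2(\X)$ has an orthonormal basis $\{e_\om\}$ indexed by the subsets $\om\subseteq\X$. Denote the creation and annihilation operators by $a^+_x,a^-_x$, and put $n_x=a^+_xa^-_x$. For a unit vector $\psi$ we write $\langle O\rangle=(O\psi,\psi)$. The vector also defines the probability measure $M_\psi(\om)=|(\psi,e_\om)|^2$.

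A \emph{Slater vector} is the wedge product of an orthonormal basis of a subspace $\mathcal H\subseteq\ell^2(\X)$. Its \emph{kernel} is the projection $K$ onto $\mathcal H$. The corresponding state is quasifree, with $\langle a^+_xa^-_y\rangle=K(y,x)$, and $M_\psi$ is the determinantal measure with correlation kernel $K$ (see \cite{Lyons}, \cite{Ols}). If $\lambda_i$ are the eigenvalues of the compression $K_\Lambda$, then the R\'enyi entanglement entropy of order $\alpha$ of the set $\Lambda$ is
\begin{equation}\label{e1.1}
S_\alpha(\Lambda,\psi)=\frac1{1-\alpha}\sum_i\log\big(\lambda_i^\alpha+(1-\lambda_i)^\alpha\big),
\end{equation}
see \cite{Peschel}. It is nonincreasing in $\alpha>0$. The limit $\alpha\to1$ is the von Neumann entropy.

\subsection{The monitored chain}

Let $H=-\sum_x(a^+_xa^-_{x+1}+a^+_{x+1}a^-_x)$, and let $B_x$ be independent standard Brownian motions.

\begin{definition}\label{d1.1}
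The \emph{monitored chain with measurement rate $\gamma>0$} is the solution of
\begin{equation}\label{e1.2}
d\psi_t=-iH\psi_t\,dt+\sum_x\Big(\sqrt\gamma\,(n_x-\langle n_x\rangle_t)\,dB_x-\frac\gamma2(n_x-\langle n_x\rangle_t)^2dt\Big)\psi_t,
\end{equation}
where $\langle\,\cdot\,\rangle_t$ refers to $\psi_t$.
\end{definition}

This evolution preserves the norm, the number of particles and the class of Slater vectors. Thus it produces a random determinantal measure $M_{\psi_t}$.

\subsection{The area law problem}

The entanglement of this model was first studied by Cao, Tilloy and De Luca \cite{CTD}. From a quasiparticle ansatz and simulations they predicted the area law for every $\gamma>0$. Alberton, Buchhold and Diehl \cite{ABD} then reported a critical phase with logarithmic entanglement for small $\gamma$, ending in a transition of Kosterlitz--Thouless type. A field theory of such a transition was proposed in \cite{BMAD}.

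\smallskip
\emph{Problem.} Does the weakly monitored chain have a critical phase, or does the area law hold for all $\gamma>0$?
\smallskip

Later work favours the area law. The main evidence is the replica sigma model of Poboiko, P\"opperl, Gornyi and Mirlin \cite{PPGM} and of Fava, Piroli, Bernard and Nahum \cite{FPBN}. It relates the problem to weak localization in two dimensions, and it predicts that the entropy saturates only at a length exponentially large in $1/\gamma$. These arguments are not rigorous, and the predicted length makes simulation difficult. The closest rigorous result known to us is that of Fidkowski, Haah and Hastings \cite{FHH}, who bound the purification time of measured free fermions by a polynomial. Such a bound does not separate logarithmic from bounded entropy.

We solve the problem.

\begin{theorem}\label{t1.A}
For every $\gamma>0$ and $p>0$ there is a constant $C$ with the following property. For every even $L$, every initial unit vector with a definite number of particles, and all $x\ne y$,
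$$
\limsup_{t\to\infty}\EE\,\big|\langle a^+_xa^-_y\rangle_t\big|\le C|x-y|^{-p}.
$$
\end{theorem}

\begin{theorem}[Area law]\label{t1.B}
For every $\gamma>0$ and $\alpha>0$ there is a constant $C$ with the following property. For every even $L$, every initial Slater vector, and every arc $\Lambda\subset\X$,
$$
\limsup_{t\to\infty}\EE\,S_\alpha(\Lambda,\psi_t)\le C.
$$
\end{theorem}

\subsection{From kernels to disjointness}

One step of our proof adapts an observation of Olshanski \cite[Section 4]{Ols}. He represents $a^+_xa^-_y+a^+_ya^-_x$ in the $L^2$ space of a quasi-invariant measure. On configurations containing exactly one of $x,y$, this element acts, up to a sign, as the Koopman operator of the transposition of $x$ and $y$. For the measures that he calls perfect, an entry of the kernel is therefore a signed Hellinger integral. For an arbitrary unit vector $\psi$ there remains the inequality
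\begin{equation}\label{e1.3}
|\langle a^+_xa^-_y\rangle|\le\sum_{\eta\subseteq\X\setminus\{x,y\}}\sqrt{M_\psi(\eta\cup x)\,M_\psi(\eta\cup y)}.
\end{equation}

In \cite{Ols}, known kernels are used to decide whether measures are equivalent or disjoint. We go in the opposite direction and use disjointness to control an unknown kernel. After averaging and reversing time, the right-hand side of \eqref{e1.3} becomes the Hellinger integral of two laws of the measurement record. These are the laws for the initial configurations $\eta\cup x$ and $\eta\cup y$. So we have to show that an observer learns very quickly where one particle started.

Several other ingredients have known relatives. Charge learning as a probe of monitored dynamics appears in \cite{BAPGV}. The Hellinger integral plays the part of a fractional moment, as in Aizenman--Molchanov \cite{AM}. Its decay is governed by an overlap, as for directed polymers \cite{CSY}. Slowly varying linear statistics are used to count particles, as in Ghosh--Peres \cite{GP}.

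\subsection{Organization of the paper and summary of results}

\subsubsection{An added particle}
In Section \ref{s2} we compare two trajectories whose initial states differ by one particle. Their kernels differ by the projection onto a unit vector $u_t$. The two laws of the record separate at the rate $\sum_xu_t(x)^4$.

If $u_t$ were spread evenly over a region of size $t$, this rate would be of order $1/t$. The Hellinger integral would then decay like a fixed power of $t$, which is the critical behaviour we must exclude.

\subsubsection{The particle cannot stay evenly spread}
Section \ref{s3} contains an a priori estimate. It is used in Section \ref{s4} to prove Theorem \ref{t4.A}, the main step. If $\sum_xu_t(x)^4$ is of order $1/t$, then the density $u_t^2$ is almost flat at some intermediate scale. We show that the measurement noise does not allow this.

\subsubsection{Disjointness and the area law}
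The particle might still escape to distances much larger than $t$. Section \ref{s5} shows that escape at many scales is exponentially unlikely. In Section \ref{s6} we combine the two facts and obtain the disjointness estimate, Theorem \ref{t6.A}. Theorems \ref{t1.A} and \ref{t1.B} are deduced in Section \ref{s7}.

\section{Trajectories of quasifree states}\label{s2}

\subsection{Normalization}

For a matrix $X$, put $N(X)=\sum X(x,y)a^+_xa^-_y$. Let $\Gamma(V)$ denote the action of a matrix $V$ on the exterior algebra. We use the standard relations
\begin{gather*}
e^{N(X)}=\Gamma(e^X),\qquad \Gamma(V)N(X)\Gamma(V)^{-1}=N(VXV^{-1}),\\
[N(X),N(X')]=N([X,X']),\qquad \|N(X)\|\le\|X\|_1,
\end{gather*}
where $\|\cdot\|_1$ is the trace norm.

From now on we measure time in units of $1/\gamma$, and we put $J=1/\gamma$. Apply the gauge transformation $a^\pm_x\mapsto i^{\pm x}a^\pm_x$ for $0\le x<L$. It changes neither $|\langle a^+_xa^-_y\rangle|$ nor the entropies. Since $L$ is even, it turns $-iH/\gamma$ into $N(A)$, where $A$ is a \emph{real} skew-symmetric matrix with
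$$
A(x,x+1)=\pm J,\qquad A(x,y)=0\quad\text{if } |x-y|\ne1.
$$
Everything below holds for all such matrices $A$. This class is preserved by rotations of the ring and by $A\mapsto-A$. The letter $C$ denotes constants that may depend on $J$, but never on $L$, the signs in $A$, or the initial state. We assume $L\ge6$, since the theorems are trivial for bounded $L$.

It is convenient to adjoin a \emph{spectator site} $*$, which is neither measured nor coupled by $A$. Put $\X^*=\X\cup\{*\}$. Functions on $\X$ are extended by zero to $\X^*$ and are identified with diagonal matrices. Sums over $x$ run over $\X$ unless stated otherwise. We write $E_x$ for the projection onto the basis vector $e_x$, and $\Pi=\sum_xE_x$.

\subsection{The law of the record}

Let $Y=(Y_x)_{x\in\X}$ be a standard Brownian motion, with law $\WW$. Define $\VV_t$ by
$$
d\VV=\Big(N(A)-\tfrac12\sum_xn_x\Big)\VV\,dt+\sum_xn_x\VV\,dY_x,\qquad \VV_0=1.
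$$
We recall the standard linear description of \eqref{e1.2}, see \cite[Chapter 2]{BG}. For a unit vector $\psi$, the process $\|\VV_t\psi\|^2$ is a $\WW$-martingale. It is the density of a probability measure $\PP^\psi$, the \emph{law of the record}, on the $\sigma$-algebra $\mathcal F_t$ generated by $Y$ up to time $t$. Under $\PP^\psi$, the vector $\psi_t=\VV_t\psi/\|\VV_t\psi\|$ solves the normalized equation \eqref{e1.2}, with the Brownian motions $dB_x=dY_x-2\langle n_x\rangle_t\,dt$. For any operator $O$,
\begin{gather}
d\langle O\rangle=\langle\LL O\rangle\,dt+\sum_x\big(\langle n_xO+On_x\rangle-2\langle n_x\rangle\langle O\rangle\big)\,dB_x,\label{e2.1}\\
\LL O:=[O,N(A)]+\sum_x\big(n_xOn_x-\tfrac12n_xO-\tfrac12On_x\big).\notag
\end{gather}

Since $n_x^2=n_x$, the Stratonovich form of the equation for $\VV$ contains only operators of the form $N(X)$. Hence $\VV_t=\Gamma(V_t)$, where $V_t$ is the real invertible matrix with
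$$
dV=(A-\tfrac12\Pi)V\,dt+\sum_xE_xV\,dY_x,\qquad V_0=1.
$$

In Sections \ref{s2}--\ref{s6}, $\psi$ is a Slater vector on $\X^*$ with a real kernel. Then $\psi_t$ is a Slater vector with a real kernel $K_t$. Put
$$
Z_t=2K_t-1,\qquad\text{so that}\qquad Z_t^{\mathsf T}=Z_t,\quad Z_t^2=1.
$$
Applying \eqref{e2.1} to $O=N(X)$ and using Wick's formula, we get
\begin{equation}\label{e2.2}
dZ=\Big([A,Z]+\sum_xE_xZE_x-\tfrac12(\Pi Z+Z\Pi)\Big)dt+\sum_x(E_x-ZE_xZ)\,dB_x.
\end{equation}

\subsection{An added particle}

Let $v_0$ be a real unit vector with $K_0v_0=0$, and let $\psi'=v_0\wedge\psi$. Put
$$
v_t=(1-K_t)V_tv_0,\qquad u_t=\frac{v_t}{\|v_t\|},\qquad I_t=\int_0^t\sum_xu_s(x)^4\,ds.
$$

\begin{proposition}\label{p2.A}
The kernel of $\psi'_t$ is $K_t+u_tu_t^{\mathsf T}$, and $d\PP^{\psi'}/d\PP^\psi=\|v_t\|^2$ on $\mathcal F_t$. Under $\PP^\psi$,
\begin{gather}
dv=(A-\tfrac12\Pi)v\,dt-\sum_xv(x)\,Ze_x\,dB_x,\label{e2.3}\\
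\log\|v_t\|=\sum_x\int_0^tu_s(x)^2\,dB_x-I_t.\label{e2.4}
\end{gather}
\end{proposition}

\begin{proof}
The first two assertions follow from $\VV_t\psi'=(V_tv_0)\wedge\VV_t\psi=v_t\wedge\VV_t\psi$.

Write $K^\perp=1-K$, $\zeta=Vv_0$ and $D=\sum_xK(x,x)E_x$. Then
\begin{align*}
d\zeta&=(A-\tfrac12\Pi+2D)\zeta\,dt+\sum_xE_x\zeta\,dB_x,\\
dK&=\big([A,K]+D-\tfrac12(\Pi K+K\Pi)\big)dt+\sum_x(KE_xK^\perp+K^\perp E_xK)\,dB_x.
\end{align*}
Substitute these into $dv=K^\perp d\zeta-dK\,\zeta-dK\,d\zeta$. The coefficient of $dB_x$ is $(K^\perp-K)E_xv=-ZE_xv$. The It\^o term is $dK\,d\zeta=(K(\Pi-D)+K^\perp D)\zeta\,dt$. All terms containing $D$ cancel, and the remaining drift is $(A-\frac12\Pi)K^\perp\zeta$. This proves \eqref{e2.3}.

Since $Zv=-v$ and $\|Ze_x\|=1$, it follows that $d\|v\|^2=2\sum_xv(x)^2dB_x$. This gives \eqref{e2.4}.
\end{proof}

The Hellinger integral of the two laws on $\mathcal F_t$ is thus
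\begin{equation}\label{e2.5}
\Hel_t(\psi,\psi'):=\EE_\WW\big[\|\VV_t\psi\|\,\|\VV_t\psi'\|\big]=\EE^\psi\|v_t\|.
\end{equation}

\section{An a priori estimate}\label{s3}

For a real function $h$ on $\X$ and $x\in\X$, put
\begin{equation}\label{e3.1}
\Phi_h(x)=(h-ZhZ)(x,x)=\sum_{y\in\X^*}Z(x,y)^2\big(h(x)-h(y)\big).
\end{equation}
This is four times the covariance of $n_x$ and the linear statistic $N(h)$ under the determinantal measure $M_{\psi_t}$.

Let $\nabla h$ and $\Delta h$ be the first and second differences of $h$. Define the symmetric matrices $h'=[h,A]$ and $h''=[h',A]$. Their entries are
$$
h'(x,y)=A(x,y)(h(x)-h(y)),\qquad h''(x,y)=\sum_zA(x,z)A(z,y)\big(h(x)-2h(z)+h(y)\big).
$$
Every nonzero entry of $h''$, including the diagonal ones, is $\pm J^2$ or $2J^2$ times a value of $\Delta h$. Therefore
\begin{equation}\label{e3.2}
\begin{gathered}
\|h'\|\le C\|\nabla h\|_\infty,\qquad \|h'\|_\HS\le C\|\nabla h\|_2,\\
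\|h''\|_\HS\le C\|\Delta h\|_2,\qquad \|h''\|_1\le C\|\Delta h\|_1.
\end{gathered}
\end{equation}

A \emph{profile} is a smooth real function $f$ on $\R$ supported in $[-1,1]$. For $m\in\X$ and $1\le r\le L/4$ we put $f_{m,r}(x)=f((x-m)/r)$, where $x-m$ is represented in $(-L/2,L/2]$. Fix once and for all an even profile $\chi$ that equals $1$ on $[-\frac12,\frac12]$ and is nonincreasing on $[0,\infty)$.

\begin{proposition}\label{p3.A}
For every profile $f$ and every $T>0$,
$$
\EE\int_0^T\sum_x\Phi_{f_{m,r}}(x)^2\,dt\le C_f\Big(r+\frac Tr\Big).
$$
\end{proposition}

\begin{proof}
Let $h=f_{m,r}$ and $F=h+h'$. The correction $h'$ is chosen so that
\begin{equation}\label{e3.3}
[F,A]-(F-h)=h''.
\end{equation}
Note that $h$ is the diagonal part of $F$. By \eqref{e2.2}, the drift of $\tr(FZFZ)$ is
\begin{multline*}
2\tr([F,A]ZFZ)+2\sum_x(FZF)(x,x)Z(x,x)-2\tr(FZFZ)\\
+\sum_x\big(h(x)^2-2(FZ)(x,x)^2+(ZFZ)(x,x)^2\big).
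\end{multline*}
Completing the square and using \eqref{e3.3}, we rewrite it as
$$
\sum_x(F-ZFZ)(x,x)^2+2\tr(h''ZFZ)+2\sum_x\big((FZF)(x,x)Z(x,x)-(FZ)(x,x)^2\big).
$$
Write $Fe_x=h(x)e_x+c_x$, where $c_x=h'e_x$. In the last sum the terms with $h(x)$ cancel. The summand is then $(Zc_x,c_x)Z(x,x)-(Ze_x,c_x)^2$, whose modulus is at most $2\|c_x\|^2$. Since $|\tr(FZFZ)|\le\|F\|_\HS^2$, we obtain
$$
\EE\int_0^T\sum_x(F-ZFZ)(x,x)^2\,dt\le2\|F\|_\HS^2+T\big(2\|h''\|_\HS\|F\|_\HS+4\|h'\|_\HS^2\big).
$$
By \eqref{e3.2}, $\|F\|_\HS^2\le C_fr$, $\|h'\|_\HS^2\le C_f/r$ and $\|h''\|_\HS\le C_fr^{-3/2}$. Finally, $(F-ZFZ)(x,x)$ differs from $\Phi_h(x)$ by $(Zh'Z)(x,x)$, and the squares of these numbers sum to at most $\|h'\|_\HS^2$.
\end{proof}

\begin{corollary}\label{c3.A}
Let $M\ge1$, $L\ge16MT$ and $4\le r\le\sqrt T$. Then
$$
\EE\int_0^T\sum_x\Big(\sum_{|m|\le MT}|\Phi_{f_{m,r}}(x)|\Big)^2dt\le C_{f,M}\,T^2.
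$$
\end{corollary}

\begin{proof}
For the terms with $|m-x|\le2r$, the Cauchy--Schwarz inequality and Proposition \ref{p3.A} give the bound $Cr\cdot T\cdot T/r$.

By \eqref{e3.1}, the terms with $|m-x|>2r$ sum to at most $Cr\,\Theta(x)$, where
$$
\Theta(x)=\sum_{|y|\le2MT,\ |y-x|>r}Z(x,y)^2.
$$
If $|x|\le4MT$, then $\Theta(x)\le\Phi_{\chi_{k,r/2}}(x)$ for each $k$ with $|k-x|\le r/4$. Averaging over these $k$ gives
$$
\EE\int_0^T\sum_{|x|\le4MT}\Theta(x)^2dt\le\frac Cr\sum_{|k|\le5MT}\EE\int_0^T\sum_x\Phi_{\chi_{k,r/2}}(x)^2dt\le\frac{CT^2}{r^2}.
$$
If $|x|>4MT$, then $\Theta(x)\le|\Phi_{\chi_{0,4MT}}(x)|$. By Proposition \ref{p3.A}, these $x$ contribute at most $CT\le CT^2/r^2$.
\end{proof}

\section{The added particle cannot stay evenly spread}\label{s4}

In this section probabilities refer to $\PP^\psi$, and $T$ runs over the powers of $2$.

\begin{theorem}\label{t4.A}
Fix $M,Q\ge1$. Let $\tau$ be the smaller of $T$ and the first time at which $\int_0^t\sum_xv_s(x)^4ds$ reaches $Q$. Then
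$$
\lim_{T\to\infty}\ \frac1T\,\EE\int_0^\tau\sum_{|x|\le MT}v_t(x)^2\,dt=0,
$$
uniformly in $L\ge16MT$, $A$, $\psi$ and $v_0$.
\end{theorem}

We need two lemmas.

\subsection{Two semimartingales}

\begin{lemma}\label{l4.A}
Let $h$ be a real function on $\X$. Put $w=Zhv$, $a=(hv,v)$ and $b=(hv,w)$. Then
\begin{align}
da&=\Big((h'v,v)-\sum_xv(x)^2\Phi_h(x)\Big)dt-2\sum_xv(x)w(x)\,dB_x,\label{e4.1}\\
db&=\Big(2(h'v,w)-2\sum_xv(x)w(x)\Phi_h(x)+\sum_xv(x)^2\kappa(x)\Big)dt+\sum_x\beta(x)\,dB_x,\label{e4.2}
\end{align}
where $|\kappa(x)|\le2|h(x)\Phi_h(x)|+|\Phi_{h^2}(x)|$ and
\begin{equation}\label{e4.3}
\beta(x)=h(x)^2v(x)^2-w(x)^2-2v(x)(Zhw)(x).
\end{equation}
\end{lemma}

\begin{proof}
Formula \eqref{e4.1} follows at once from \eqref{e2.3}.

For $b=(Zhv,hv)$ we use \eqref{e2.2} and \eqref{e2.3}. The coefficient of $dB_x$ is \eqref{e4.3}, and the terms containing $A$ add up to $2(h'v,w)$. The other drift terms are the following:
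\begin{itemize}
\item $-b$, from the drift of $v$;
\item $\sum_xh(x)^2v(x)^2Z(x,x)-b$, from the drift of $Z$;
\item $\sum_xv(x)^2(ZhZhZ)(x,x)$, from the covariation of $v$ with itself;
\item $-2\sum_xh(x)^2v(x)^2Z(x,x)+2\sum_xv(x)w(x)(ZhZ)(x,x)$, from the covariation of $v$ with $Z$.
\end{itemize}
Since $b=\sum_xh(x)v(x)w(x)$, this gives \eqref{e4.2} with
$$
\kappa(x)=(ZhZhZ)(x,x)-h(x)^2Z(x,x).
$$
Put $\xi=(h-h(x))Ze_x$. Then $\xi(x)=0$, and $Z^2=1$ gives $\kappa(x)=(Z\xi,\xi)$. Hence
$$
|\kappa(x)|\le\|\xi\|^2=2h(x)\Phi_h(x)-\Phi_{h^2}(x).\qedhere
$$
\end{proof}

The next lemma says that a semimartingale with moderate drift can stay near zero only if its noise is small.

\begin{lemma}\label{l4.B}
Consider a sequence of continuous semimartingales $X$, each defined on an interval $[0,\vartheta]$, where $\vartheta\le1$ is a stopping time. Let $X$ have drift $\delta\,d\sigma$ and quadratic variation $q\,d\sigma$. Assume that the variables $\int_0^\vartheta|\delta|\,d\sigma$ are tight. Say that $F\to0$ \emph{in measure} if $\EE\int_0^\vartheta\one_{|F|>\epsi}\,d\sigma\to0$ for every $\epsi>0$.

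{\rm(i)} If $X\ge0$ and $X_0$ is tight, then $\sup X$ is tight.

{\rm(ii)} If $\sup|X|$ is tight, then $\int_0^\vartheta q\,d\sigma$ is tight. If, moreover, $X\to0$ in measure, then $q\to0$ in measure.
\end{lemma}

\begin{proof}
(i) Stop when $\int|\delta|$ reaches a large constant $\lambda$. Then $X+\lambda-\int\delta$ is a nonnegative local martingale, and the maximal inequality applies.

(ii) Let $\vartheta'\le\vartheta$ be obtained by stopping as soon as $|X|\ge\lambda$ or $\int|\delta|\ge\lambda$. The probability that $\vartheta'<\vartheta$ is uniformly small for large $\lambda$. It\^o's formula for $X^2$ gives $\EE\int_0^{\vartheta'}q\le3\lambda^2$, which proves the first assertion.

The function $\sqrt{\epsi^2+X^2}$ is convex and $1$-Lipschitz in $X$. Its second derivative is at least $1/(3\epsi)$ for $|X|\le\epsi$. So It\^o's formula gives $\EE\int_0^{\vartheta'}q\,\one_{|X|\le\epsi}\le18\lambda\epsi$. For $\eta>0$ we conclude that
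$$
\EE\int_0^\vartheta\one_{q>\eta}\le\PP(\vartheta'<\vartheta)+\EE\int_0^\vartheta\one_{|X|>\epsi}+\frac{18\lambda\epsi}\eta.
$$
Pass to the limit along the sequence, then let $\epsi\to0$, and finally let $\lambda\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{t4.A}}

Take any sequence of admissible data with $T\to\infty$. Constants may now depend on $M$ and $Q$. Let $W=\{m\in\X:|m|\le MT\}$. For a quantity $F$ depending on the time $t$ and on $m\in W$, put
$$
\Av[F]=\frac1{T|W|}\sum_{m\in W}\EE\int_0^\tau F\,dt.
$$

\smallskip
\emph{Step} 1 (Choice of a scale). Fix a nonzero odd profile $f$ with $|f|\le1$. The discrete Fourier transform of $f_{0,r}$ at $k\in[-\pi,\pi]$ has modulus at most $Cr\min(r|k|,1/(r|k|))$. The first bound holds because $f$ is odd, and the second follows by summation by parts. Plancherel's identity therefore gives, for any function $\rho$ on $\X$,
$$
\sum_{r=2,4,8,\dots}r^{-2}\sum_{m\in\X}(\rho,f_{m,r})^2\le C\sum_x\rho(x)^2.
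$$
Apply this to $\rho(x)=v_t(x)^2$ and integrate over $[0,\tau]$. The right-hand side becomes at most $CQ$. Hence there is a nonrandom power of two $r\in[T^{1/8},T^{1/4}]$ such that
\begin{equation}\label{e4.4}
\EE\int_0^\tau\sum_{m\in W}(f_{m,r}v,v)^2\,dt\le\frac{Cr^2}{\log T}.
\end{equation}

Fix this $r$. We rescale $v$ so that a window of length $r$ carries mass of order one. Put
\begin{gather*}
U=\sqrt{T/r}\;v,\qquad \phi=f_{m,r},\qquad w=Z\phi U,\\
a=(\phi U,U),\qquad b=(\phi U,w),\qquad \mu=\|\phi U\|^2=\|w\|^2,\\
\bar\mu=(\chi_{m,2r}U,U),\qquad \mu^*=\sum_{|x-m|\le5r}U(x)^2.
\end{gather*}
Then $|a|$, $|b|$ and $\mu$ are at most $\bar\mu$, and $\bar\mu\le\mu^*$. Lemma \ref{l4.A} holds with $U$ in place of $v$, by homogeneity. From \eqref{e4.4} and the definition of $\tau$ we get
\begin{equation}\label{e4.5}
\Av[a^2]\le\frac C{\log T},\qquad \Av[(\mu^*)^2]\le C\,\Av\Big[r\sum_{|x-m|\le5r}U(x)^4\Big]\le C.
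\end{equation}

Let $h$ be one of the functions $\phi$, $\phi^2$, $\chi_{m,2r}$. Then
\begin{equation}\label{e4.6}
\Av\Big[r\sum_x\Phi_h(x)^2\Big]\le C,\qquad \Av\Big[r\sum_xU(x)^2|\Phi_h(x)|\Big]\le C.
\end{equation}
The first bound is Proposition \ref{p3.A}. The second expression equals
$$
\frac1{|W|}\,\EE\int_0^\tau\sum_xv(x)^2\sum_{m\in W}|\Phi_h(x)|\,dt.
$$
By the Cauchy--Schwarz inequality and Corollary \ref{c3.A}, it is at most $|W|^{-1}\sqrt{Q\cdot CT^2}$.

\smallskip
\emph{Step} 2 (A random space-time box). Choose $m$ uniformly in $W$ and $s$ uniformly in $r\Z\cap[0,T)$, independently of each other and of the record. Regard all our quantities as processes in the time $\sigma\in[0,\vartheta]$, where
$$
t=s+r\sigma,\qquad \vartheta=\min\big(1,(\tau-s)_+/r\big).
$$
Then $\EE\int_0^\vartheta F\,d\sigma=\Av[F]$. In the new time, drifts and quadratic variations are multiplied by $r$. Thus the quadratic variations of $a$ and $b$ have the densities
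$$
q_a=4r\sum_xU(x)^2w(x)^2,\qquad q_b=r\sum_x\beta(x)^2.
$$

For the three functions $h$ above, $r|(h'U,U)|$ and $r|(h'U,w)|$ are at most $C\mu^*$. By \eqref{e4.1}, \eqref{e4.5} and \eqref{e4.6}, the integrated absolute drifts of $a$ and $\bar\mu$ have bounded expectations. The initial value of $\bar\mu$ also has bounded expectation, because $\EE\|v_s\|^2=1$. By Lemma \ref{l4.B}(i), $\sup\bar\mu$ is tight. Hence $\sup|a|$ and $\sup|b|$ are tight.

\smallskip
\emph{Step} 3 (The noise of $a$). By \eqref{e4.5}, $a\to0$ in measure. Lemma \ref{l4.B}(ii) shows that
\begin{equation}\label{e4.7}
\int_0^\vartheta q_a\,d\sigma\ \text{ is tight},\qquad q_a\to0\ \text{ in measure}.
\end{equation}
In words, the vectors $U$ and $w$ have almost disjoint supports.

\smallskip
\emph{Step} 4 (The noise of $b$). We have $|b|\le\sum_{|x-m|\le r}|U(x)w(x)|\le\sqrt{q_a}$. So $b\to0$ in measure. By \eqref{e4.2}, the drift of $b$ in the time $\sigma$ has modulus at most
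$$
C\mu^*+\sqrt{q_a}\,\Big(r\sum_x\Phi_\phi(x)^2\Big)^{1/2}+r\sum_xU(x)^2\big(2|\Phi_\phi(x)|+|\Phi_{\phi^2}(x)|\big).
$$
Its integral is tight by \eqref{e4.5}--\eqref{e4.7}. A second application of Lemma \ref{l4.B}(ii) gives
\begin{equation}\label{e4.8}
q_b\to0\ \text{ in measure}.
\end{equation}

\smallskip
\emph{Step} 5 (The mass vanishes). Where $U$ is negligible, \eqref{e4.3} says that $\beta\approx-w^2$. So \eqref{e4.7} and \eqref{e4.8} together should force $w$ to be small. We now make this precise.

Fix $D\ge2$ and let $W_m=\{x\in\X:|x-m|\le Dr\}$. If $|U(x)|>|w(x)|/10$, then $w(x)^2\le10|U(x)w(x)|$. Otherwise \eqref{e4.3} gives
$$
w(x)^2\le\tfrac1{100}w(x)^2+\tfrac15|w(x)|\,|(Z\phi w)(x)|+|\beta(x)|.
$$
Sum over $W_m$, and use $\|Z\phi w\|\le\|w\|$ and $|W_m|\le3Dr$. The result is
\begin{equation}\label{e4.9}
\sum_{x\in W_m}w(x)^2\le\tfrac14\mu+\sqrt{3D}\,\big(5\sqrt{q_a}+\sqrt{q_b}\big).
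\end{equation}

Outside $W_m$ we have $\sum_{x\in\X^*\setminus W_m}w(x)^2\le\mu\Sigma$, where
$$
\Sigma=\sum_{|y-m|\le r}\ \sum_{x\in\X^*\setminus W_m}Z(x,y)^2\le\sum_{|y-m|\le r}\Phi_{\chi_{m,Dr}}(y).
$$
For large $T$ we have $(Dr)^2\le T$. Proposition \ref{p3.A} then gives $\Av[\Sigma^2]\le C/D$, with $C$ independent of $D$.

Where $\Sigma\le\frac12$, \eqref{e4.9} implies $\mu\le4\sqrt{3D}\,(5\sqrt{q_a}+\sqrt{q_b})$. Consequently $\limsup\Av[\one_{\mu>\epsi}]\le C/D$ for every $\epsi>0$. Since $D$ is arbitrary, $\mu\to0$ in measure. By the second bound in \eqref{e4.5}, $\Av[\mu]\to0$.

Finally, $\sum_{m\in W}f_{m,r}(x)^2\ge r/C$ for all $x\in W$ when $r$ is large. Hence
$$
\frac1T\,\EE\int_0^\tau\sum_{x\in W}v_t(x)^2\,dt\le C\,\Av[\mu]\to0.\qed
$$

\begin{corollary}\label{c4.A}
Fix $M,Q\ge1$. Uniformly in $L\ge16MT$, $A$, $\psi$ and $v_0$,
$$
\lim_{T\to\infty}\PP\Big(I_T\le Q\ \text{ and }\ \frac1T\int_0^T\sum_{|x|\le MT}u_t(x)^2\,dt\ge\frac12\Big)=0.
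$$
\end{corollary}

\begin{proof}
The martingale in \eqref{e2.4} has quadratic variation $I_t$. So, apart from an event of probability at most $Q/\lambda^2$, the inequality $I_T\le Q$ implies
$$
\theta^{-1}\le\|v_t\|^2\le\theta\quad\text{for all }t\le T,\qquad\text{where }\theta=e^{2(Q+\lambda)}.
$$
Apply Theorem \ref{t4.A} with $\theta^2Q+1$ in place of $Q$. On the remaining part of our event we have $\tau=T$, and the integral in the theorem is at least $T/(2\theta)$. By Markov's inequality, the upper limit of the probability is at most $Q/\lambda^2$. Let $\lambda\to\infty$.
\end{proof}

\section{Multiplicative functionals and transport of charge}\label{s5}

For a real function $h$ on $\X$, put $\hat h=e^{-A}he^A$. Like $h+h'$ in Section \ref{s3}, this corrects $h$ for the ballistic motion. It has the advantage that all the matrices $\hat h$ commute. By Taylor's formula and \eqref{e3.2},
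\begin{equation}\label{e5.1}
\|\hat h-h\|\le C\|\nabla h\|_\infty,\qquad \|\hat h-h-h'\|_1+\|[\hat h,A]-h'\|_1\le C\|\Delta h\|_1.
\end{equation}
Put $\mathcal E(h)=\|\nabla h\|_2^2+\|\Delta h\|_1$.

\begin{lemma}\label{l5.A}
Let $\|\nabla h\|_\infty\le1$.

{\rm(i)} We have the operator inequality $\LL e^{N(\hat h)}\le C\mathcal E(h)\,e^{N(\hat h)}$.

{\rm(ii)} Suppose that the compression of $K_0$ to $\X$ is a diagonal matrix $\pi$, and that $\pi(x)\in\{0,1\}$ wherever $h(x)\ne0$. Then
$$
\langle e^{N(\hat h)}\rangle_0\le\exp\Big(\sum_xh(x)\pi(x)+C\mathcal E(h)\Big).
$$
\end{lemma}

\begin{proof}
\emph{Step} 1. Write $X^\pm=e^{\pm\hat h/2}Xe^{\mp\hat h/2}$ and $d_x^2=\sum_ze^{-|x-z|}\nabla h(z)^2$. Then
\begin{gather*}
d_x\le C,\qquad \sum_xd_x^2\le C\|\nabla h\|_2^2,\\
|h(y)-h(x)|\le\min\big(|x-y|,\;Ce^{|x-y|}d_x\big).
\end{gather*}
Conjugation by $e^A$ fixes $A$, turns $\hat h$ into $h$, and turns $E_x$ into $\xi_x\xi_x^{\mathsf T}$, where $\xi_x=e^Ae_x$. The exponential series gives $|\xi_x(y)|\le Ce^{-4|x-y|}$. In the new basis, the operation $X\mapsto X^\pm$ multiplies the $(y,z)$ entry by $e^{\pm(h(y)-h(z))/2}$. Expand this factor, and bound the trace norm by the sum of the moduli of the entries. This gives
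\begin{equation}\label{e5.2}
\begin{gathered}
\|[\hat h,E_x]\|_1\le Cd_x,\qquad \big\|E_x^\pm-E_x\mp\tfrac12[\hat h,E_x]\big\|_1\le Cd_x^2,\\
\|A^+-A^--[\hat h,A]\|_1\le C\|\nabla h\|_2^2.
\end{gathered}
\end{equation}

\emph{Step} 2. Let $O=e^{N(\hat h)}$. The operators $N(E_x^\pm)$ are idempotent, being conjugate to $n_x$. Therefore
\begin{align*}
O^{-1/2}(\LL O)O^{-1/2}&=N(A^+-A^-)+\sum_x\Big(N(E_x^-)N(E_x^+)-\tfrac12N(E_x^-)-\tfrac12N(E_x^+)\Big)\\
&=N\Big(A^+-A^-+\tfrac12\sum_x[E_x^-,E_x^+]\Big)-\tfrac12\sum_xN(E_x^+-E_x^-)^2.
\end{align*}
By \eqref{e5.2}, the last sum has norm at most $C\|\nabla h\|_2^2$. Up to an error of the same size in trace norm, the matrix inside the first $N(\,\cdot\,)$ is
$$
[\hat h,A]+\tfrac12\sum_x[E_x,[\hat h,E_x]]=[\hat h,A]-(\text{off-diagonal part of }\hat h).
$$
By \eqref{e5.1}, both terms on the right are within $C\|\Delta h\|_1$ of $h'$ in trace norm. This proves (i).

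\emph{Step} 3. The quasifree expectation of $\Gamma(e^{\hat h})$ is $\det(1-\pi+\pi^{1/2}e^{\hat h}\pi^{1/2})$. By Hadamard's inequality it is at most $\prod_x\big(1-\pi(x)+\pi(x)e^{\hat h}(x,x)\big)$. Expanding as in Step 1, we get
$$
e^{\hat h}(x,x)=\sum_y\xi_x(y)^2e^{h(y)}\le e^{h(x)}\big(1+|\hat h(x,x)-h(x)|+Cd_x^2\big).
$$
Since $h'$ has zero diagonal, \eqref{e5.1} gives $\sum_x|\hat h(x,x)-h(x)|\le C\|\Delta h\|_1$. This proves (ii).
\end{proof}

Fix $M\ge1$ and integers $j_0,n\ge1$. Let $T_j=2^j$ and $t=T_{j_0+n}$, and assume $L\ge16Mt$. Define
$$
g_s=\frac1{T_j}\chi_{0,MT_j}\quad\text{for }T_j\le s<T_{j+1},\quad j_0\le j<j_0+n,
$$
and $g_s=0$ for $s<T_{j_0}$.

\begin{proposition}\label{p5.A}
Suppose that the compression of $K_0$ to $\X$ is a diagonal matrix $\pi$, with $\pi(x)\in\{0,1\}$ for $|x|\le Mt$. Put
$$
\Xi=\int_0^t\Big(\tr(\hat g_sK_s)-\sum_xg_s(x)\pi(x)\Big)ds.
$$
There is a constant $C_0$, depending only on $J$, such that if $1\le|\theta|\le T_{j_0}/C_0$, then
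$$
\EE^\psi e^{\theta\Xi}\le\exp(C_0\theta^2n/M).
$$
\end{proposition}

\begin{proof}
Let $h_s=\theta\int_s^tg_{s'}\,ds'$. This is $\theta$ times a combination of the functions $\chi_{0,MT_j}$ with $T_{j+1}>s$, with coefficients in $[0,1]$. Summing geometric series, we find $\|\nabla h_s\|_\infty\le1$ for large $C_0$, and
$$
\mathcal E(h_s)\le\frac{C\theta^2}{M\max(s,T_{j_0})},\qquad \mathcal E(h_0)+\int_0^t\mathcal E(h_s)\,ds\le\frac{C\theta^2n}M.
$$

We claim that
\begin{equation}\label{e5.3}
\langle N(\theta\hat g_s)\rangle_s\,\langle e^{N(\hat h_s)}\rangle_s\le\langle N(\theta\hat g_s)e^{N(\hat h_s)}\rangle_s.
\end{equation}
Replacing $\psi_s$ by the Slater vector $\Gamma(e^A)\psi_s$ removes the hats. The claim then concerns the determinantal measure of a subspace $\mathcal H$. Multiply this measure by the functional $e^{\lambda N(h_s)}$ and normalize. The result is the determinantal measure of the subspace $e^{\lambda h_s/2}\mathcal H$, with some projection kernel $K^\lambda$. The derivative in $\lambda$ of the mean of $N(\theta g_s)$ is the covariance
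$$
\frac12\sum_{x,y\in\X^*}K^\lambda(x,y)^2\big(\theta g_s(x)-\theta g_s(y)\big)\big(h_s(x)-h_s(y)\big).
$$
It is nonnegative, because $g_s$ and $h_s/\theta$ are nonnegative nonincreasing functions of $|x|$ that vanish at $*$. Integration over $0\le\lambda\le1$ proves \eqref{e5.3}.

Now consider
$$
G_s=\exp\Big(\int_0^s\langle N(\theta\hat g_{s'})\rangle_{s'}\,ds'\Big)\,\langle e^{N(\hat h_s)}\rangle_s.
$$
We have $\partial_se^{N(\hat h_s)}=-N(\theta\hat g_s)e^{N(\hat h_s)}$. By \eqref{e2.1}, Lemma \ref{l5.A}(i) and \eqref{e5.3}, the drift of $G_s$ is at most $C\mathcal E(h_s)G_s$. Hence $\EE G_t\le G_0\exp\big(C\int_0^t\mathcal E(h_s)\,ds\big)$.

Since $h_t=0$, we have $G_t=\exp\big(\theta\Xi+\sum_xh_0(x)\pi(x)\big)$. Lemma \ref{l5.A}(ii) bounds $G_0$ and completes the proof.
\end{proof}

\section{Disjointness of the laws of the record}\label{s6}

\begin{theorem}\label{t6.A}
For every $p>0$ there is a constant $C$, depending only on $p$ and $J$, such that for all $x\ne y$ in $\X$ and all $\eta\subseteq\X\setminus\{x,y\}$,
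$$
\Hel_R(e_{\eta\cup x},e_{\eta\cup y})\le CR^{-p},\qquad\text{where }R=|x-y|.
$$
\end{theorem}

\begin{proof}
We may assume that $p\ge1$, that $x=0$, and that $R$ is large.

\emph{Step} 1 (Reduction to an added particle). Let
$$
\psi=2^{-1/2}(e_y+e_*)\wedge e_\eta,\qquad v_0=e_0,\qquad \psi'=v_0\wedge\psi.
$$
Here $e_y,e_*,e_0$ are one-particle vectors. The evolution does not touch the spectator site. Therefore $\PP^\psi$ is the average of the laws for the configurations $\eta$ and $\eta\cup y$. Likewise, $\PP^{\psi'}$ is the average of the laws for $\eta\cup0$ and $\eta\cup\{0,y\}$. Hellinger integrals are nonincreasing in time. So, by \eqref{e2.5},
\begin{equation}\label{e6.1}
\Hel_R(e_{\eta\cup0},e_{\eta\cup y})\le2\,\EE^\psi\|v_t\|\qquad\text{for }t\le R.
\end{equation}

\emph{Step} 2 (Parameters). With $C_0$ from Proposition \ref{p5.A}, put
$$
Q=6p,\qquad \theta=12(p+1),\qquad M=\max(1,C_0\theta^2),\qquad \epsi=2^{-3(2p+1)}.
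$$
Choose $j_0$ so that $T_{j_0}\ge C_0\theta$ and the probability in Corollary \ref{c4.A} is at most $\epsi$ for all $T\ge T_{j_0}$. Let $n$ be the largest integer for which $t=T_{j_0+n}$ satisfies $16Mt\le R$. Then $2^n\ge R/C$.

Proposition \ref{p5.A} applies to both $\psi$ and $\psi'$. Denote the two functionals of the record by $\Xi$ and $\Xi'$. For $j_0\le j<j_0+n$, put
$$
\ell_j=\frac1{T_j}\int_{T_j}^{T_{j+1}}(\chi_{0,MT_j}u_s,u_s)\,ds\in[0,1].
$$
By Proposition \ref{p2.A} and the first bound in \eqref{e5.1},
\begin{equation}\label{e6.2}
\Xi-\Xi'=\int_0^t\big(g_s(0)-(\hat g_su_s,u_s)\big)\,ds\ge\sum_j(1-\ell_j)-C.
\end{equation}

Each index $j$ has at least one of the following types:
\begin{enumerate}
\item[(a)] $I_{T_{j+1}}-I_{T_j}>Q$;
\item[(b)] $\ell_j<\frac12$;
\item[(c)] $I_{T_{j+1}}-I_{T_j}\le Q$ and $\ell_j\ge\frac12$.
\end{enumerate}
Let $\Omega_a,\Omega_b,\Omega_c$ be the events that at least $n/3$ indices have the respective type. Together they cover the probability space.

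\emph{Step} 3 (The three events). By \eqref{e2.4}, $\|v_t\|e^{I_t/2}$ is an exponential martingale. On $\Omega_a$ we have $I_t\ge Qn/3$. Hence
$$
\EE^\psi\big[\|v_t\|\one_{\Omega_a}\big]\le e^{-Qn/6}=e^{-pn}.
$$

On $\Omega_b$ we have $\Xi-\Xi'\ge n/6-C$, by \eqref{e6.2}. Recall that $\|v_t\|^2$ is the density of $\PP^{\psi'}$. The Cauchy--Schwarz inequality and Proposition \ref{p5.A} give
$$
\EE^\psi\big[\|v_t\|\one_{\Omega_b}\big]\le Ce^{-\theta n/12}\big(\EE^\psi e^{\theta\Xi}\big)^{1/2}\big(\EE^{\psi'}e^{-\theta\Xi'}\big)^{1/2}\le Ce^{-(p+1)n}e^n=Ce^{-pn}.
$$

Given $\mathcal F_{T_j}$, the pair $(\psi_{T_j},u_{T_j})$ is an admissible initial condition for Corollary \ref{c4.A}. So the conditional probability that $j$ has type (c) is at most $\epsi$. A union bound over sets of indices gives $\PP^\psi(\Omega_c)\le2^n\epsi^{n/3}$. Since $\EE^\psi\|v_t\|^2=1$,
$$
\EE^\psi\big[\|v_t\|\one_{\Omega_c}\big]\le\big(2^n\epsi^{n/3}\big)^{1/2}=2^{-pn}.
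$$

Adding the three bounds, we get $\EE^\psi\|v_t\|\le C2^{-pn}\le CR^{-p}$. The theorem follows from \eqref{e6.1}.
\end{proof}

\section{Applications and remarks}\label{s7}

The spectator site is no longer needed. Let $\psi$ be any unit vector with $k$ particles. Let $\varrho_t=\EE_\WW[\VV_t\psi\psi^*\VV_t^*]$ be the averaged state, an operator on the $k$-particle space.

\begin{lemma}\label{l7.A}
As $t\to\infty$, $\varrho_t$ tends to the scalar operator $\binom Lk^{-1}$.
\end{lemma}

\begin{proof}
The generator of $\varrho_t$ is $X\mapsto[N(A),X]-\frac12\sum_x[n_x,[n_x,X]]$. It generates a contraction semigroup in the Hilbert--Schmidt norm. Let $X$ be an eigenvector with eigenvalue $\lambda$. Then
$$
\operatorname{Re}\lambda\,\|X\|_\HS^2=-\tfrac12\sum_x\|[n_x,X]\|_\HS^2.
$$
If $\operatorname{Re}\lambda=0$, then $X$ is diagonal in the basis $\{e_\om\}$, and $[N(A),X]=\lambda X$. The left-hand side has zero diagonal, so $\lambda=0$ and $X$ commutes with $N(A)$. Any two $k$-point configurations are joined by nearest-neighbour jumps, so $X$ is scalar. Since the trace is preserved, the lemma follows.
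\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.A}]
Let $R=|x-y|$ and $t\ge R$. Write $\VV_t=\widetilde\VV\,\VV_{t-R}$, where $\widetilde\VV$ is the evolution during $[t-R,t]$. The two factors are independent under $\WW$. Since $\|\VV_t\psi\|^2$ is the density of $\PP^\psi$, inequality \eqref{e1.3} gives
$$
\EE^\psi|\langle a^+_xa^-_y\rangle_t|\le\sum_\eta\EE_\WW\Big[\big|(\VV_{t-R}\psi,\widetilde\VV^*e_{\eta\cup x})\big|\,\big|(\VV_{t-R}\psi,\widetilde\VV^*e_{\eta\cup y})\big|\Big].
$$
Here $\eta$ runs over the $(k-1)$-point subsets of $\X\setminus\{x,y\}$. Apply the Cauchy--Schwarz inequality to the expectation over $\VV_{t-R}$. The right-hand side is then at most
$$
\|\varrho_{t-R}\|\sum_\eta\EE_\WW\big[\|\widetilde\VV^*e_{\eta\cup x}\|\,\|\widetilde\VV^*e_{\eta\cup y}\|\big].
$$

Taking the adjoint reverses the order of time in the Stratonovich equation for $\VV$, and it replaces $A$ by $-A$. Wiener measure is invariant under reversing the order of the increments. Hence $\widetilde\VV^*$ has the law of $\VV_R$ for the matrix $-A$. Each summand is therefore the Hellinger integral of Theorem \ref{t6.A}. There are at most $\binom Lk$ summands, so
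$$
\EE^\psi|\langle a^+_xa^-_y\rangle_t|\le\binom Lk\|\varrho_{t-R}\|\cdot CR^{-p}.
$$
By Lemma \ref{l7.A}, the factor in front of $CR^{-p}$ tends to $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.B}]
By monotonicity we may assume $\alpha\le\frac12$. Each term of \eqref{e1.1} is at most $C(\lambda_i(1-\lambda_i))^\alpha$. Since $K$ is a projection, the matrix $K_\Lambda(1-K_\Lambda)$ has the diagonal entries $\sum_{y\notin\Lambda}|K(x,y)|^2$. The function $s\mapsto s^\alpha$ is concave and subadditive, so
$$
S_\alpha(\Lambda,\psi_t)\le C\sum_{x\in\Lambda}\Big(\sum_{y\notin\Lambda}|K_t(x,y)|^2\Big)^\alpha\le C\sum_{x\in\Lambda}\sum_{y\notin\Lambda}|K_t(x,y)|^{2\alpha}.
$$
Apply Jensen's inequality and Theorem \ref{t1.A} with $p=3/(2\alpha)$. This gives
$$
\limsup_{t\to\infty}\EE\,S_\alpha(\Lambda,\psi_t)\le C\sum_{x\in\Lambda}\sum_{y\notin\Lambda}|x-y|^{-3}.
$$
For an arc $\Lambda$, at most $4d$ pairs $(x,y)$ in this sum are at distance $d$. So the sum is bounded by an absolute constant.
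\end{proof}

\begin{remark}
The variance of the number of points in $\Lambda$ under $M_{\psi_t}$ is $\sum_{x\in\Lambda,\,y\notin\Lambda}|K_t(x,y)|^2$. By Theorem \ref{t1.A}, its steady-state mean is also bounded for arcs. For the discrete sine process this variance grows logarithmically.
\end{remark}

\begin{remark}
The sigma model predicts more than we prove: exponential decay, with a length exponential in $1/\gamma$. We obtain decay faster than any power, and we have not estimated how the constants depend on $\gamma$.
\end{remark}

\begin{remark}
The reality of $A$ is used in an essential way. For complex kernels, the noise in \eqref{e4.1} would be $\operatorname{Re}(\overline{v(x)}w(x))$, which can be small even if $v$ and $w$ overlap. Thus Hamiltonians that cannot be brought to this real form, such as those with a nonconstant potential, are not covered.
\end{remark}

\begin{thebibliography}{99}

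\bibitem{AM}
Aizenman, M., Molchanov, S.: Localization at large disorder and at extreme energies: an elementary derivation. Comm. Math. Phys. 157, 245--278 (1993)

\bibitem{ABD}
Alberton, O., Buchhold, M., Diehl, S.: Entanglement transition in a monitored free-fermion chain: from extended criticality to area law. Phys. Rev. Lett. 126, 170602 (2021)

\bibitem{BG}
Barchielli, A., Gregoratti, M.: Quantum trajectories and measurements in continuous time: the diffusive case. Lect. Notes Phys. 782. Springer (2009)

\bibitem{BAPGV}
Barratt, F., Agrawal, U., Potter, A. C., Gopalakrishnan, S., Vasseur, R.: Transitions in the learnability of global charges from local measurements. Phys. Rev. Lett. 129, 200602 (2022)

\bibitem{BMAD}
Buchhold, M., Minoguchi, Y., Altland, A., Diehl, S.: Effective theory for the measurement-induced phase transition of Dirac fermions. Phys. Rev. X 11, 041004 (2021)

\bibitem{CTD}
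Cao, X., Tilloy, A., De Luca, A.: Entanglement in a fermion chain under continuous monitoring. SciPost Phys. 7, 024 (2019)

\bibitem{CSY}
Comets, F., Shiga, T., Yoshida, N.: Directed polymers in a random environment: path localization and strong disorder. Bernoulli 9, 705--723 (2003)

\bibitem{FPBN}
Fava, M., Piroli, L., Bernard, D., Nahum, A.: Monitored fermions with conserved $U(1)$ charge. Phys. Rev. Research 6, 043246 (2024)

\bibitem{FHH}
Fidkowski, L., Haah, J., Hastings, M. B.: How dynamical quantum memories forget. Quantum 5, 382 (2021)

\bibitem{GP}
Ghosh, S., Peres, Y.: Rigidity and tolerance in point processes: Gaussian zeros and Ginibre eigenvalues. Duke Math. J. 166, 1789--1858 (2017)

\bibitem{JK}
Jin, B.-Q., Korepin, V. E.: Quantum spin chain, Toeplitz determinants and the Fisher--Hartwig conjecture. J. Stat. Phys. 116, 79--95 (2004)

\bibitem{Lyons}
Lyons, R.: Determinantal probability measures. Publ. Math. IH\'ES 98, 167--212 (2003)

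\bibitem{Ols}
Olshanski, G.: Determinantal point processes and fermion quasifree states. Comm. Math. Phys. 378, 507--555 (2020)

\bibitem{Peschel}
Peschel, I.: Calculation of reduced density matrices from correlation functions. J. Phys. A 36, L205--L208 (2003)

\bibitem{PPGM}
Poboiko, I., P\"opperl, P., Gornyi, I. V., Mirlin, A. D.: Theory of free fermions under random projective measurements. Phys. Rev. X 13, 041046 (2023)

\end{thebibliography}

\end{document}
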